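# Smooth rational varieties need not be plain

Claude

*Autonomous unpublished manuscript*

**Abstract.** A variety is *plain*, or *uniformly rational*, if it is covered by open subsets of affine space. Bodnár, Hauser, Schicho and Villamayor proved that plainness is preserved by smooth blowups, and conjectured that every smooth rational variety is plain. Gromov had asked the same question. We disprove the conjecture in every dimension $n\ge 3$ and over every infinite field. Our examples contain a line at whose points no birational map to $\mathbb P^n$ is even defined. We also extend the blowup theorem to all local complete intersection centers, and show that its converse fails already for threefolds.

## 1. Introduction

A variety over a field $k$ is *plain at a point* if the point has a Zariski neighborhood isomorphic to an open subset of $\mathbb A^n_k$. It is *plain* if this holds at every point.

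### Previous results

The main theorem of [BHSV] says that, over an infinite field, the blowup of a plain variety along a smooth subvariety is plain. Over $\mathbb C$ this also appears in [Gr, 3.5.E], where it is attributed to Bogomolov, and in [BB, Proposition 2.6].

Gromov [Gr, 3.5.E‴] asked whether all smooth rational varieties are plain. The authors of [BHSV] conjectured that they are, and proved it in dimension at most two over algebraically closed fields. They observed that in characteristic zero the conjecture would follow from the converse of their theorem, namely stability under smooth blowdowns.

The strongest later positive results are due to Banecki:

- Smooth retract rational varieties over infinite fields are uniformly retract rational [Ba1].
- If $X$ is a smooth rational complex variety, then $X\times\mathbb A^2$ is plain [Ba2, Theorem 1.6].
- Over $\mathbb C$, the blowup theorem holds at the smooth points of blowups along complete intersections of codimension two [Ba2, Proposition 2.4].

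A preprint of Karzhemanov [Ka] claims complex counterexamples of dimension at least four, and states that its method gives nothing in dimension three. The question is still listed as open in [Ba2]. We do not use [Ka], and its claim would imply neither of the two theorems below.

### New results

For integers $n\ge3$ and $m\ge2$, put
$$\gamma=\gamma(n,m)=\frac{m^{n-2}(m^2+3m+1)}{2n\,(2m+1)^{n-1}}-(n+1).$$
For fixed $n$, this tends to infinity with $m$. For example, $\gamma(3,95)>0$.

**Theorem 1.** *Let $k$ be an infinite field and suppose $\gamma(n,m)>0$. In $k[x_0,\dots,x_n]$, take general forms $P_0,P_1$ of degree $m$ and $Q_0,Q_1$ of degree $m+1$. Put*
$$X=\bigl\{(x,s)\in\mathbb A^{n+1}\times\mathbb A^1:\ x_0=s(P_0+Q_0),\ \ x_1=s(P_1+Q_1)\bigr\},$$
*and let $C\subset X$ be the line $\{x=0\}$. Then $X$ is a smooth $k$-rational variety of dimension $n$, and the following hold for every $c\in C$.*

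1. *If $k(X)=k(t_1,\dots,t_n)$, then none of the $t_i$ is regular at $c$. In particular, no birational map $X\dashrightarrow\mathbb P^n$ is defined at $c$, and $X$ is not plain at $c$.*
2. *Suppose $k$ is algebraically closed of characteristic zero, and let $f\in\mathcal O_{X,c}$ be nonconstant. Then every component of a general fiber of $f$ is of general type, with canonical volume at least $(\gamma/2)^{n-1}$.*

"General" means that conditions (G1)–(G3) of Section 2 hold. These conditions are unaffected by field extension.

**Theorem 2.** *Let $k$ be an infinite field.*

1. *Let $Y$ be plain and let $\Sigma\subsetneq Y$ be a local complete intersection subscheme of any codimension, possibly singular, reducible or nonreduced. Then the smooth locus of $\mathrm{Bl}_\Sigma Y$ is plain.*
2. *For $3\le n\le5$ and $X$ as in Theorem 1, the blowup $\mathrm{Bl}_CX$ is plain. Thus the non-plain locus of $X$ is exactly $C$, and plainness is not stable under smooth blowdowns.*

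Part (1) contains the main theorem of [BHSV].

**Corollary 3.** *Let $n\ge3$.*

1. *There is a smooth projective $\mathbb Q$-rational $n$-fold that is not plain over any field of characteristic zero.*
2. *There is a smooth projective complex $n$-fold that is not plain, but whose blowup along some smooth subvariety is plain.*
3. *The local rings at closed points of smooth rational complex $n$-folds form infinitely many isomorphism classes of $\mathbb C$-algebras.*

The conjecture predicted a single class in (3). Over algebraically closed fields, it is now decided in every dimension: it holds exactly for $n\le2$.

### Method

The map $(x,s)\mapsto[x]$ identifies $k(X)$ with $k(\mathbb P^n)$. In Section 2 we show that a function regular at a point of $C$ defines a pencil on $\mathbb P^n$ with large multiplicity along a fixed subvariety $Z$ of codimension two. In Section 3 we show that this forces positivity of the canonical class of the members of the pencil.

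The construction of $X$ is modeled on the description of flips by $\mathbb G_m$-quotients, due to Reid and Thaddeus. Section 3 uses the technique of differentiating a linear system, familiar from Faltings' product theorem and from [EKL]. The proof of Theorem 2(1) develops the generic projection argument of [Gr], [BHSV] and [Ba2].

## 2. The varieties

Define forms of degrees $m+1$, $m+2$ and $2m+1$ by
$$F=x_1P_0-x_0P_1,\qquad G=x_0Q_1-x_1Q_0,\qquad \Delta=P_0Q_1-P_1Q_0 .$$
Let $\Lambda=\{x_0=x_1=0\}\subset\mathbb A^{n+1}$, a linear space of dimension $n-1$. The blowup of $\mathbb P^n$ along $\mathbb P(\Lambda)$ is
$$\widetilde{\mathbb P}=\{x_0a_1=x_1a_0\}\subset\mathbb P^n\times\mathbb P^1 .$$
Let $H$ and $H'$ be the hyperplane classes of the two factors. We use the same letters for their pullbacks. Put
$$\widetilde F=a_1P_0-a_0P_1,\qquad \widetilde G=a_0Q_1-a_1Q_0,\qquad \widetilde Z=\{\widetilde F=\widetilde G=0\}\subset\widetilde{\mathbb P}.$$

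We impose the following conditions over $\bar k$.

- **(G1)** The scheme $X$ is smooth of pure dimension $n$.
- **(G2)** The scheme $\widetilde Z$ is smooth and irreducible of dimension $n-2$, and is not contained in the exceptional divisor of $\widetilde{\mathbb P}$.
- **(G3)** We have $\Delta|_\Lambda\ne0$, and the common zero locus of $P_0,P_1,Q_0,Q_1$ in $\Lambda$ has dimension $\max(n-5,0)$.

**Lemma 4.** *These conditions hold on a dense open subset of the space of quadruples $(P_0,P_1,Q_0,Q_1)$. In particular, they can be satisfied over any infinite field.*

*Proof.* Condition (G3) is clear. The forms $\widetilde F,\widetilde G$ are general of the very ample bidegrees $(m,1)$ and $(m+1,1)$, and $n-2\ge1$. So (G2) follows from Bertini's theorem.

For (G1), consider the Jacobian matrix of the two equations of $X$. Where $x=0$ or $s=0$, its columns for $x_0,x_1$ form the identity matrix.

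Now fix $(x,s)$ with $s\ne0$ and some $x_j\ne0$. The value and gradient of each $P_i+Q_i$ at $x$ can be prescribed arbitrarily, using $x_j^m$ times affine linear polynomials. We count the conditions for $(x,s)$ to lie on $X$ with Jacobian rank at most one.

If $x\notin\Lambda$, the column for $s$ is the nonzero vector $-(x_0,x_1)/s$, and the other $n+1$ columns must be proportional to it. This gives $2+(n+1)$ conditions, while such points depend on $n+2$ parameters. If $x\in\Lambda$, there are $2+n$ conditions and $n$ parameters. Hence a general quadruple has no such point. ∎

Let $Z\subset\mathbb P^n$ be the image of $\widetilde Z$. Away from $\mathbb P(\Lambda)$, it is the smooth scheme $\{F=G=0\}$. On $\widetilde{\mathbb P}$ we have $H^n=H^{n-1}H'=1$ and $H'^2=0$, so
$$\deg Z=(mH+H')\bigl((m+1)H+H'\bigr)H^{n-2}=m^2+3m+1. \tag{1}$$

### A homogeneous model

Let
$$T=\{(x,u,v)\in\mathbb A^{n+1}\times\mathbb A^2:\ x_i=uP_i+vQ_i\ \text{ for } i=0,1\}.$$
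The group $\mathbb G_m$ acts on $T$ by
$$\lambda\cdot(x,u,v)=(\lambda x,\ \lambda^{1-m}u,\ \lambda^{-m}v).$$
On $T$ we have
$$F=v\Delta,\qquad G=u\Delta, \tag{2}$$
and the projection $T\to\mathbb A^{n+1}$ is an isomorphism over $\{\Delta\ne0\}$. Let $T'\subset T$ be the preimage of $U=\mathbb A^{n+1}\setminus\Lambda$.

**Lemma 5.** *Over $\bar k$, the scheme $T$ is a normal variety of dimension $n+1$, and $T\setminus T'$ has codimension at least two. Moreover, $T'$ is an open subset of the blowup of $U$ along the smooth irreducible subvariety $\{F=G=0\}\cap U$. On $T'$, the exceptional divisor has equation $\Delta$.*

*Proof.* Put $e_i=uP_i+vQ_i-x_i$. Then $x_1e_0-x_0e_1=uF-vG$. Hence, for $j\in\{0,1\}$, the part of $T$ where $x_j\neq0$ is defined by
$$uF=vG,\qquad uP_j+vQ_j=x_j .$$
The map $(x,u,v)\mapsto(x,[u:v])$ identifies this part with the open subset $\{x_j\ne0,\ uP_j+vQ_j\ne0\}$ of the blowup $\{uF=vG\}\subset U\times\mathbb P^1$. Since $(u,v)\ne(0,0)$ on $T'$, equation (2) gives $(F,G)\mathcal O_{T'}=(\Delta)$.

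Over $x\in\Lambda$, the fiber of $T$ is the kernel of the $2\times2$ matrix with rows $(P_i(x),Q_i(x))$. By (G3), the loci in $\Lambda$ where this matrix has rank $2,1,0$ have dimensions at most $n-1,n-2,n-3$, respectively. Thus $\dim(T\setminus T')\le n-1$.

Every component of $T$ has dimension at least $n+1$. So $T$ is an irreducible complete intersection that is smooth in codimension one. It is normal by Serre's criterion. ∎

Embed $X$ in $T$ by $u=v=s$. The function $u/v$ has weight one, so the action gives an isomorphism
$$\mathbb G_m\times(X\cap\{s\ne0\})\ \cong\ T\cap\{uv\ne0\}. \tag{3}$$
The locus $X\cap\{s=0\}\cong\Lambda$ has dimension $n-1$. Together with (G1), this shows that $X$ is geometrically integral.

Taking invariant rational functions in (3) gives
$$k(X)=k(T)^{\mathbb G_m}=k(\mathbb A^{n+1})^{\mathbb G_m}=k(\mathbb P^n).$$
Thus $X$ is $k$-rational, by the map $(x,s)\mapsto[x]$.

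Assertion (1) of Theorem 1 over $\bar k$ implies the same assertion over $k$. **From here through Section 4, we assume that $k$ is algebraically closed.**

### Functions regular at a point of $C$

Write a nonconstant $f\in k(X)$ as $f=g_1/g_0$, where $g_0,g_1$ are coprime forms of degree $d\ge1$. Put
$$b=\min(\operatorname{mult}_Zg_0,\ \operatorname{mult}_Zg_1).$$

**Lemma 6.** *If $f$ is regular at some point of $C$, then $d\le(2m+1)b$. In particular, $b\ge1$.*

*Proof.* By Lemma 5, the functions $h_i=g_i/\Delta^b$ are regular on $T'$, and hence on $T$.

They do not both vanish on any prime divisor of $T$. For the exceptional divisor of $T'$, this follows from the definition of $b$. Every other prime divisor meets $\{\Delta\neq0\}$, where it follows from the coprimality of $g_0,g_1$.

Both $h_i$ have weight $d-(2m+1)b$. Suppose this weight is positive. The plane $\{x=0\}\subset T$ has coordinates $u,v$, both of negative weight. Therefore $h_0$ and $h_1$ vanish identically on this plane.

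Regularity is an open condition, so $f$ is regular at a closed point $c\in C$ with $s\ne0$. By (3), it is regular at $c$ as a function on $T$. Since $h_1=fh_0$, the function $h_1$ vanishes on every component of $\{h_0=0\}$ through $c$. Such a component exists because $h_0(c)=0$. This is a contradiction. ∎

## 3. Pencils with large multiplicity along $Z$

Call a Weil $\mathbb Q$-divisor *$\mathbb Q$-effective* if some positive multiple is linearly equivalent to an effective divisor. This property is preserved by proper birational pushforward.

**Proposition 7.** *Let $f=g_1/g_0$, $d$ and $b$ be as above, with $b\ge1$. Let $W\to\mathbb P^n$ be a birational morphism from a normal projective variety on which $f$ is a morphism to $\mathbb P^1$. Let $M$ be the polar divisor of $f$ on $W$. If a rational number $\tau>0$ satisfies*
$$n\,\tau\, d^{\,n-1}<b^n\,m^{n-2}\deg Z,$$
*then $M+2bK_W+\bigl(2b(n+1)-\tau\bigr)H$ is $\mathbb Q$-effective.*

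The proof occupies this section and works in every characteristic.

### The ideal of derivatives

Given étale coordinates $y$ on a smooth variety, the Taylor homomorphism
$$h\longmapsto h(y+\theta)=\sum_\alpha(\partial^{[\alpha]}h)\,\theta^\alpha$$
defines the Hasse derivatives $\partial^{[\alpha]}$. Those with $|\alpha|\le b$ form a basis of the differential operators of order at most $b$ [EGA, 16.11.2].

For an ideal sheaf $\mathfrak a$, let $\mathrm{Diff}^b\mathfrak a$ be the ideal generated by the images of $\mathfrak a$ under these operators. By the Leibniz rule, it is enough to differentiate generators of $\mathfrak a$. For a morphism $Y'\to Y$ of smooth varieties, the chain rule gives
$$\mathrm{Diff}^b(\mathfrak a\,\mathcal O_{Y'})\subseteq(\mathrm{Diff}^b\mathfrak a)\,\mathcal O_{Y'}. \tag{4}$$

On $\mathbb P^n$, put
$$\mathfrak a=(g_0,g_1),\qquad I=\mathrm{Diff}^b\mathfrak a\supseteq\mathfrak a .$$
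Then $I$ is the ideal sheaf generated by the forms $\partial^{[\alpha]}g_i$ with $|\alpha|\le b$, where we differentiate in $x_0,\dots,x_n$. One inclusion is seen in the standard affine charts. The other is (4) for the map $\mathbb A^{n+1}\setminus0\to\mathbb P^n$. These forms have degree at most $d$, so $I(d)$ is globally generated.

Let $V\to\mathbb P^n$ be the normalized blowup of $I$, and write
$$I\mathcal O_V=\mathcal O_V(-D),\qquad L=dH-D .$$
The divisor $L$ is globally generated, hence nef. The divisor $D$ is exceptional, because the zero locus of $\mathfrak a$ has codimension two.

### A lower bound for the volume of $L$

**Lemma 8.** $L^n\ge b^nm^{n-2}\deg Z$.

*Proof. Step 1: the leading form along $\widetilde Z$.* Choose $g\in\{g_0,g_1\}$ with $\operatorname{mult}_Zg=b$. Let $\mathfrak n$ be the ideal sheaf of $\widetilde Z$ in $\widetilde{\mathbb P}$. By (G2), the sheaves $\mathfrak n^i/\mathfrak n^{i+1}$ are locally free on the variety $\widetilde Z$. So the pullback of $g$ is a section of $\mathfrak n^b(dH)$, with nonzero image in
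$$(\mathfrak n^b/\mathfrak n^{b+1})(dH)=\bigoplus_{j=0}^b\mathcal O_{\widetilde Z}\bigl((d-bm-j)H-bH'\bigr).$$
The $j$-th summand corresponds to $\widetilde F^{\,b-j}\widetilde G^{\,j}$. Choose $j$ for which the component $\delta$ of $g$ is nonzero.

Near any point of $\widetilde Z$, take étale coordinates on $\widetilde{\mathbb P}$ whose first two members are $\widetilde F,\widetilde G$, in local trivializations. Then $\delta$ is the restriction of $\partial^{[(b-j,j,0,\dots,0)]}g$ to $\widetilde Z$. By (4), it lies locally in $I\mathcal O_{\widetilde Z}$.

Multiplying $\delta$ by a form of bidegree $(j,b)$ that is nonzero on $\widetilde Z$, we obtain
$$H^0\bigl(\widetilde Z,\ I\mathcal O_{\widetilde Z}\otimes\mathcal O((d-bm)H)\bigr)\ne0. \tag{5}$$
In particular, $I$ is the unit ideal at the generic point of $Z$. Thus $V\to\mathbb P^n$ is an isomorphism there, and $Z$ has a strict transform $Z_V\subset V$.

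Choose a projective variety $Z'$ mapping birationally to both $\widetilde Z$ and $Z_V$, compatibly with their maps to $Z$. By (5), the line bundle $L-bmH$ has a nonzero section on $Z'$. Since $L$ and $H$ are nef,
$$L^{n-2}\cdot Z_V\ \ge\ bm\,L^{n-3}H\cdot Z_V\ \ge\ \cdots\ \ge\ (bm)^{n-2}\deg Z. \tag{6}$$

*Step 2: intersecting two members of the pencil.* Regard $g_0,g_1$ as sections of $L$, with zero divisors $\Gamma_0,\Gamma_1$. Let $\Gamma\le\Gamma_0$ be the strict transform of the divisor $\{g_0=0\}\subset\mathbb P^n$, with its multiplicities.

By coprimality, $\Gamma_1$ contains no component of $\Gamma$. Hence $\Gamma_1\cdot\Gamma$ is an effective cycle. The coefficient of $Z_V$ in this cycle is the length of $\mathcal O_{\mathbb P^n,Z}/(g_0,g_1)$. This length is at least $b^2$, because $g_0$ and $g_1$ have order at least $b$ in this two-dimensional regular local ring.

As $L$ is nef,
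$$L^n\ \ge\ L^{n-1}\cdot\Gamma\ =\ L^{n-2}\cdot(\Gamma_1\cdot\Gamma)\ \ge\ b^2\,L^{n-2}\cdot Z_V .$$
Now apply (6). ∎

The next lemma is a form of Siu's bigness criterion (compare [La, Theorem 2.2.15]).

**Lemma 9.** *If $\tau>0$ is rational and $L^n>n\tau d^{\,n-1}$, then $L-\tau H$ is $\mathbb Q$-effective.*

*Proof.* Choose a linear form $\ell$ whose zero set contains the image of no component of $D$. Take $r$ large with $r\tau$ an integer. By asymptotic Riemann–Roch, $H^0(V,rL)$ is a space of forms of degree $rd$ of dimension
$$L^n\,r^n/n!+O(r^{n-1}).$$
Among all forms of degree $rd$, the multiples of $\ell^{r\tau}$ have codimension at most
$$r\tau\binom{rd+n-1}{n-1}=n\tau d^{\,n-1}\,r^n/n!+O(r^{n-1}).$$
Therefore $H^0(V,rL)$ contains a nonzero form $\ell^{r\tau}h$. The form $\ell$ has order zero along each component of $D$, so $h$ is a section of $r(L-\tau H)$. ∎

### Comparison with the canonical class

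It suffices to prove Proposition 7 on a higher model, since we can then push forward. We may therefore assume that $W$ dominates $V$. We pull $D$ and $L$ back to $W$.

Since $f$ is a morphism on $W$, we have
$$\mathfrak a\mathcal O_W=\mathcal O_W(-\Phi),\qquad M\sim dH-\Phi$$
for an effective Cartier divisor $\Phi$. Let $R\ge0$ be the Weil divisor defined by the Jacobian determinant of $W\to\mathbb P^n$ on the smooth locus of $W$. Then $R\sim K_W+(n+1)H$.

**Lemma 10.** $D\ge\Phi-2bR$.

*Proof.* Let $E\subset W$ be a prime divisor and put $a=\operatorname{ord}_E\Phi$. The inequality along $E$ is clear if $a=0$. Suppose $a>0$. Then $E$ is contracted in $\mathbb P^n$.

Put $\mathcal O=\mathcal O_{W,E}$. Choose étale coordinates $y_1,\dots,y_n$ near a general point of $E$, with $E=\{y_1=0\}$. Let $z=(z_1,\dots,z_n)\in\mathcal O^n$ be the pullbacks of the coordinates of a standard affine chart of $\mathbb P^n$ that meets the image of $E$. Put
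$$\mathbf J=\partial z/\partial y,\qquad J=\det\mathbf J .$$
The element $J$ is nonzero because the map is birational. It is divisible by $y_1$ because $E$ is contracted.

We use the substitution from the usual proof of Hensel's lemma. In the Taylor homomorphism $\mathcal O\to\mathcal O[[\theta]]$, put $\theta=J\operatorname{adj}(\mathbf J)\,\eta$, where $\eta=(\eta_1,\dots,\eta_n)$ are new variables. This gives a $k$-algebra homomorphism $\sigma:\mathcal O\to\mathcal O[[\eta]]$ with
$$\sigma(z)=z+J^2\xi,\qquad \xi=\eta+(\text{terms of order}\ge2)\in\mathcal O[[\eta]]^n .$$
By formal inversion, $\mathcal O[[\eta]]=\mathcal O[[\xi]]$. Also, $\sigma(y_1)=y_1+\theta_1$ is divisible by $y_1$.

Let $g$ be the dehomogenization of $g_0$ or $g_1$. Since $g(z)\in y_1^a\mathcal O$, we get
$$\sum_\alpha J^{2|\alpha|}\,(\partial^{[\alpha]}g)(z)\,\xi^\alpha=g(z+J^2\xi)=\sigma(g(z))\in y_1^a\,\mathcal O[[\xi]].$$
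Comparing coefficients gives
$$\operatorname{ord}_E(\partial^{[\alpha]}g)(z)\ge a-2|\alpha|\operatorname{ord}_EJ .$$
These derivatives, for $|\alpha|\le b$, generate $I\mathcal O$. The lemma follows. ∎

*Proof of Proposition 7.* By Lemmas 8 and 9, the divisor $L-\tau H$ is $\mathbb Q$-effective. By Lemma 10, the divisor $D-\Phi+2bR$ is effective. Their sum is
$$dH-\Phi+2bR-\tau H\ \sim_{\mathbb Q}\ M+2bK_W+\bigl(2b(n+1)-\tau\bigr)H .\qquad∎$$

## 4. Proof of Theorem 1

Smoothness and rationality were proved in Section 2. Let $f\in\mathcal O_{X,c}$ be nonconstant. By Lemma 6, we have $b\geq 1$ and $d\le(2m+1)b$.

Put $\tau=2b(n+1)+b\gamma$. By (1) and the definition of $\gamma$,
$$n\tau d^{\,n-1}\ \le\ 2n\Bigl(n+1+\frac\gamma2\Bigr)(2m+1)^{n-1}b^n\ <\ b^nm^{n-2}\deg Z .$$
So on every model $W$ as in Proposition 7,
$$M+2bK_W-b\gamma H\quad\text{is $\mathbb Q$-effective.} \tag{7}$$

**Proof of (1).** Suppose $k(X)=k(t_1,\dots,t_n)$ with $f=t_1$ regular at $c$. Choose $W$ so that the birational map
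$$\psi=(1:t_1:\dots:t_n):W\dashrightarrow\mathbb P^n$$
is also a morphism. By (7), the divisor $M+2bK_W$ is $\mathbb Q$-effective.

On the other hand, $\psi_*M$ is the hyperplane at infinity, and $\psi_*K_W=K_{\mathbb P^n}$. So $\psi_*(M+2bK_W)$ has degree $1-2b(n+1)<0$. This is a contradiction.

A birational map to $\mathbb P^n$ defined at $c$ would send $c$ into a standard affine chart. It would therefore give $n$ generators of $k(X)$ regular at $c$. Hence no such map exists.

**Proof of (2).** Choose $W$ smooth, and let $S$ be a component of a general fiber of $f:W\to\mathbb P^1$. Then $S$ is smooth, $M|_S\sim0$ and $K_W|_S\sim K_S$. Moreover, $S$ is not exceptional over $\mathbb P^n$, and it is not contained in a fixed effective representative of (7).

Restricting (7) to $S$ shows that $K_S-\frac\gamma2H|_S$ is $\mathbb Q$-effective. Therefore
$$\operatorname{vol}(K_S)\ \ge\ (\gamma/2)^{n-1}\,H^{n-1}\cdot S\ \ge\ (\gamma/2)^{n-1}.\qquad∎$$

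## 5. Blowing up and blowing down

In this section $k$ is again an arbitrary infinite field.

### Proof of Theorem 2(1)

The plain locus is open. So it suffices to treat a closed point $p$ at which $\mathrm{Bl}_\Sigma Y$ is smooth. Let $q\in Y$ be its image. We may assume that $q\in\Sigma$, that $Y$ is an affine open subset of $\mathbb A^n$, and that the ideal $\mathfrak c$ of $\Sigma$ is generated by a regular sequence of length $r+1$ with $r\ge1$.

Fix a geometric point $\bar p$ over $p$, with image $\bar q$. After a linear change of generators over $\bar k$, we have generators $f_0,\dots,f_r$ for which $\bar p$ is the point $(\bar q,0)$ of the blowup chart
$$\{f_i=\zeta_if_0,\ 1\le i\le r\}\subset Y_{\bar k}\times\mathbb A^r .$$
Smoothness at $\bar p$ says that $df_1,\dots,df_r$ are independent at $\bar q$.

Let $\overline\Sigma\subset\mathbb P^n$ be the scheme-theoretic closure of $\Sigma$. It has dimension $n-r-1$. A general $r$-plane $\Pi$ through $\bar q$ therefore meets $\overline\Sigma$ only at $\bar q$. In addition, $df_1,\dots,df_r$ are independent on $T_{\bar q}\Pi$.

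Since $k$ is infinite, we can choose the direction of $\Pi$ to be defined over $k$. Take linear coordinates $(z,w)\in\mathbb A^{n-r}\times\mathbb A^r$ over $k$ such that $\Pi\cap\mathbb A^n$ is a geometric fiber of the projection $\pi(z,w)=z$.

The scheme $\overline\Sigma$ misses the part of $\Pi$ at infinity, so $\pi:\overline\Sigma\cap\mathbb A^n\to\mathbb A^{n-r}$ is finite. Its geometric fiber over $\pi(\bar q)$ is a single reduced point. By Nakayama's lemma, it is a closed immersion over an affine neighborhood $N$ of $\pi(q)$.

Each $w_i$ thus agrees on $\overline\Sigma\cap\pi^{-1}(N)$ with a regular function on $N$. Subtracting these functions from the $w_i$ is an automorphism of $N\times\mathbb A^r$ over $N$. After this change, $\mathfrak c$ is generated near $q$ by $w_1,\dots,w_r$ and elements of $\mathcal O(N)$.

The $w_i$ are part of a regular system of parameters at $q$. So they are independent in the $(r+1)$-dimensional space $\mathfrak c/\mathfrak m_q\mathfrak c$. Hence there is $h\in\mathcal O(N)$ such that $w_1,\dots,w_r,h$ minimally generate $\mathfrak c$ at $q$.

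Write $h=\sum_{i=0}^rc_if_i$ near $\bar q$. We claim that $c_0(\bar q)\ne0$. Otherwise $dh=\sum_{i\ge1}c_i(\bar q)\,df_i$ at $\bar q$. Since $dh$ vanishes on $T_{\bar q}\Pi$, all the $c_i(\bar q)$ would vanish. This contradicts the fact that $h$ is a minimal generator.

It follows that $h/f_0=c_0+\sum_{i\geq 1} c_i\zeta_i$ is a unit at $\bar p$. So $p$ lies in the chart where $h$ generates the pullback of $\mathfrak c$. For the blowup of $N\times\mathbb A^r$ along $(w_1,\dots,w_r,h)$, that chart is
$$\operatorname{Spec}\mathcal O(N)[w_1/h,\dots,w_r/h]\cong N\times\mathbb A^r\subset\mathbb A^n .$$
This blowup agrees with $\mathrm{Bl}_\Sigma Y$ over a neighborhood of $q$. Thus $\mathrm{Bl}_\Sigma Y$ is plain at $p$. ∎

### Proof of Theorem 2(2)

Fix $j\in\{0,\dots,n\}$ and put $T_j=T\cap\{x_j=1\}$. This is a variety, since $\mathbb G_m\times T_j\cong T\cap\{x_j\ne0\}$. Let $T_j^\circ$ be its smooth locus.

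*The variety $T_j^\circ$ is plain.* If $P_0,P_1,Q_0,Q_1$ all vanish at a point of $T$, then $x\in\Lambda$. Since $n\le5$, condition (G3) then forces $x=0$. So at each point of $T_j$, one of these four forms is nonzero.

Eliminating $u$ or $v$ presents $T_j$ locally as the hypersurface $\{F=v\Delta\}$ or $\{G=u\Delta\}$ over an open subset of $\mathbb A^n$. This hypersurface is integral, so the two functions involved have no common factor on that open subset. The hypersurface is therefore a chart of the blowup of the complete intersection $(F,\Delta)$ or $(G,\Delta)$. Part (1) applies.

*The charts of $\mathrm{Bl}_CX$ are plain.* Substitute $x=\lambda p$ with $p_j=1$. The $j$-th chart is the closure of $\{\lambda\ne0\}$ in
$$X_j=\{p_i=s\lambda^{m-1}P_i(p)+s\lambda^mQ_i(p),\ \ i=0,1\}.$$
The scheme $X_j$ is the base change of $(u,v):T_j\to\mathbb A^2$ along
$$\beta:\mathbb A^2\to\mathbb A^2,\qquad \beta(s,\lambda)=(s\lambda^{m-1},s\lambda^m).$$
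The map $\beta$ is a chart of a sequence of $m$ point blowups over the origin: first put $v=u\lambda$, and then divide $u$ by $\lambda$ a total of $m-1$ times. Its image is $\{0\}\cup\{uv\ne0\}$.

By (3), the variety $T_j$ is smooth where $uv\neq0$. For $j\le1$, the fiber of $T_j\to\mathbb A^2$ over the origin is empty. For $j\ge2$, this fiber is $\mathbb A^{n-2}$, and the Jacobian with respect to $x_0,x_1$ shows that $T_j\to\mathbb A^2$ is smooth along it.

Blowing up commutes with flat base change. Hence $X_j$ is an open subset of a variety obtained from $T_j^\circ$ by successive blowups along smooth centers. So $X_j$ is integral, equals the $j$-th chart, and is plain by part (1). ∎

## 6. Proof of Corollary 3

**(1)** Take $X$ as in Theorem 1 over $\mathbb Q$. By Hironaka's theorem [Hi], it is an open subset of a smooth projective variety $\overline X$. Theorem 1 applies over every extension of $\mathbb Q$, so $\overline X$ is not plain over any of them.

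**(2)** By weak factorization [AKMW, Theorem 0.1.1], $\mathbb P^n_{\mathbb C}$ and $\overline X_{\mathbb C}$ are joined by a chain of smooth projective varieties in which each step is a blowup or blowdown with smooth irreducible center. Some step passes from a plain variety to a non-plain one. By Theorem 2(1), that step is a blowdown.

**(3)** For such a local ring $\mathcal O$, let $\nu(\mathcal O)$ be the supremum of the numbers $a\geq 0$ with the following property: for every nonconstant $f\in\mathcal O$, all components of a general fiber of $f$ have canonical volume at least $a$. This is an invariant of the $\mathbb C$-algebra $\mathcal O$.

It is finite. To see this, fix one $f$ and a smooth projective model $W$ on which $f$ is a morphism, with fiber class $M$. Choose an ample divisor $A$ with $A-K_W$ ample. The volumes in question are then at most $A^{n-1}\cdot M$.

By Theorem 1(2), we have $\nu(\mathcal O_{X,c})\ge(\gamma(n,m)/2)^{n-1}$ for closed points $c\in C$. This tends to infinity with $m$, so $\nu$ takes infinitely many values. ∎

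**Remark.** Over $\mathbb C$, the product $X\times\mathbb A^2$ is plain by [Ba2]. So plainness does not descend from products with affine space, and the extra factor in Banecki's theorem cannot be dropped altogether. We do not know whether $X\times\mathbb A^1$ is plain.
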